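\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mhat}{\widehat{\mathcal{M}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

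\title[Uniqueness of the moonshine VOA]{Uniqueness of the moonshine vertex operator algebra in the unitary case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every unitary holomorphic vertex operator algebra of central charge $24$ with zero weight one subspace is isomorphic to the moonshine vertex operator algebra. This settles the unitary case of the uniqueness conjecture of Frenkel, Lepowsky and Meurman. It follows that there are exactly $71$ unitary holomorphic vertex operator algebras of central charge $24$.
\end{abstract}

\maketitle

\section{Introduction}

Holomorphic vertex operator algebras (VOAs) $V$ of central charge $24$ with $V_1\neq0$ are well understood. There are $70$ of them, and each is determined by the Lie algebra $V_1$ (see \cite{EMS,Ho,BLS} and the references there). They can be assembled from lattice VOAs and ten cyclic orbifolds attached to the Leech lattice \cite{Ho}, and the determination of the automorphism groups of these orbifolds was completed in \cite{BLS}. The case $V_1=0$ has remained open. Frenkel, Lepowsky and Meurman conjectured in \cite{FLM} that the moonshine VOA $V^\natural$ is the only example.

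The conjecture is known when $V$ is assumed to contain some recognizable structure. This is the case if $V_2$ is isomorphic to the Griess algebra of the Monster \cite{DGL}, if $V$ has a Virasoro frame \cite{LY}, or if $V$ has an automorphism whose orbifold construction yields the Leech lattice VOA (cf.\ \cite{Tu}). The difficulty is to produce such a structure from the axioms.

Recently, Carpi and Codogni \cite{CC} showed that $V$ and $V^\natural$ would have the same partition function in every genus if the slope of the moduli space $\Mbar_g$ of stable curves were greater than $6$ for all $g$. However, Bakker and Grushevsky \cite{BG} have since proved that this slope tends to zero.

In this article, we prove the conjecture for unitary VOAs, using only curves of genus at most $11$ (see Theorem \ref{T:main}).

\begin{maintheorem}
Let $V$ be a unitary holomorphic VOA of central charge $24$ with $V_1=0$. Then $V\cong V^\natural$.
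\end{maintheorem}

Nothing is assumed about the automorphisms or the subalgebras of $V$. Our proof does need unitarity, so the conjecture without this hypothesis is not settled here.

Our method is to construct Ising vectors in $V$, that is, generators of simple Virasoro subalgebras of central charge $1/2$.

First, we compare $V$ with $V^\natural$. Consider a scalar obtained by composing components of vertex operators and their adjoints, in such a way that the total weight never exceeds $23$. We show that it has the same value for $V$ and $V^\natural$, however long the composition is (Theorem \ref{T:transfer}). The argument extends that of \cite{CC} to pointed curves. It rests on the fact that a general curve of genus $11$ with ten marked points moves in a pencil on a K3 surface \cite{MM,Lo}.

The comparison gives a linear functional $E$ on the polynomials of degree at most $11$ on $V_2$ which behaves like an average over Ising vectors (Proposition \ref{P:E}). Next, we extend $E$ to all degrees, as in a truncated moment problem (cf.\ \cite{CF}). There is a polynomial $p(x,y)$ of degree $4$ in each variable such that, for Ising vectors $e,f$ of $V^\natural$, the vector $p(e,f)\,e_{(1)}f$ is nonzero only when $e=f$. Convolution with this kernel raises the degree of a functional by one. To show that the convolution is well defined, we redo part of Sakuma's analysis of two Ising vectors \cite{Sa,HRS} while keeping track of degrees. The Nullstellensatz then gives two commuting Ising vectors in $V$ (Theorem \ref{T:Ising}), and an orbifold argument finishes the proof.

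The article is arranged as follows. Section 2 collects facts about Griess algebras, Ising vectors and conformal blocks. In Section 3, we prove the comparison theorem. In Section 4, we study polynomial relations of Ising vectors. In Section 5, we construct Ising vectors in $V$, and in Section 6 we identify $V$ with $V^\natural$.

\section{Preliminary}

We begin by fixing notation and recalling the results that we use.

\subsection{VOAs and Griess algebras}

A \emph{holomorphic} VOA is a rational, $C_2$-cofinite, self-dual VOA of CFT-type which is its own unique irreducible module. We say that $V$ is \emph{of moonshine type} if it is holomorphic of central charge $24$ and $V_1=0$.

Let $(\cdot|\cdot)$ be the invariant bilinear form with $(\vac|\vac)=1$. A VOA is \emph{unitary} if it has a real form, containing the conformal vector $\omega$, on which $(\cdot|\cdot)$ is positive-definite (see \cite{CKLW}). The VOA $V^\natural$ is unitary and of moonshine type, and its automorphism group is the Monster.

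Let $V$ be of moonshine type. For $a\in V_h$, we write $a(m)=a_{(m+h-1)}$, so that $L(m)=\omega(m)$. The \emph{Griess algebra} is $B=V_2$ with the commutative product $ab=a_{(1)}b$. Let $R_a$ denote multiplication by $a$. We identify $B\otimes B$ with $\mathrm{End}(B)$ by the form, and set $a\wedge b=a\otimes b-b\otimes a$. For $x,y\in B$, set
\[
u=(x|y),\qquad v=(xy|xy),\qquad w(x,y)=x_{(0)}y-\tfrac12L(-1)(xy)\in V_3.
\]
Then $w(y,x)=-w(x,y)$, and the zero mode of $w(x,y)$ acts on $B$ as $[R_x,R_y]$. The commutator formula and $V_1=0$ give
\begin{align}
[y(m),y(n)]&=\tfrac{m-n}{2}\,(y^2)(m+n)+\delta_{m+n,0}\tfrac{m^3-m}{6}(y|y),\label{Eq:comm}\\
(a_{(-1)}b|c_{(-1)}d)&=(a|c)(b|d)+(a|d)(b|c)+(ab|cd)+2(ac|bd)-(ad|bc),\label{Eq:V4}\\
(w(x,y)|w(x,y))&=(x^2|y^2)-v.\label{Eq:V3}
\end{align}

\subsection{Ising vectors of the moonshine VOA}

An \emph{Ising vector} is an element $e\in B$ such that $e^2=2e$, $(e|e)=1/4$ and $\chi(e)=0$, where
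\[
\chi(y)=\bigl(64y(-2)^3+93y(-3)^2-264y(-4)y(-2)-108y(-6)\bigr)\vac.
\]
Equivalently, $e$ generates the simple Virasoro VOA $L(1/2,0)$. It defines an automorphism $\tau_e$ of $V$, which is $-1$ on the isotypic component of $L(1/2,1/16)$ and $1$ on the other components \cite{Mi}.

The following facts can be found in \cite{Co,Mi,Sa}. The real form of $V^\natural$ contains a Monster orbit $\cE$ of Ising vectors, which corresponds to the class $2A$ under $e\mapsto\tau_e$. For $e\in\cE$, the operator $R_e$ has the eigenvalues $2,0,\frac12,\frac1{16}$, and its $2$-eigenspace is spanned by $e$. The form $(ab|c)$ is nonzero on a triple of the other eigenspaces exactly when the eigenvalues are, up to order,
\begin{equation}\label{Eq:fusion}
(0,0,0),\quad(0,\tfrac12,\tfrac12),\quad(0,\tfrac1{16},\tfrac1{16}),\quad(\tfrac12,\tfrac1{16},\tfrac1{16}).
\end{equation}

We grade $\R[u,v]$ by $\deg u=1$ and $\deg v=2$. Set
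\[
U=2^{10}u,\qquad M=2^{10}\left(\tfrac{512}{7}(v-12u^2-u)+\tfrac14\right).
\]
For $(x,y)=(e,f)\in\cE\times\cE$, we have $M=2^{10}(f|\tau_ef)$. The values of $U$ and $M$ depend only on the conjugacy class of $\tau_e\tau_f$, and they are listed in Table \ref{Table:pairs}.

\begin{table}[ht]
\caption{Pairs of Ising vectors of $V^\natural$}\label{Table:pairs}
\begin{tabular}{|c|r|r|r|}
\hline
Class&$U$&$M$&Coefficient\\ \hline
$1A$&$256$&$256$&$1$\\
$2A$&$32$&$256$&$-81000$\\
$2B$&$0$&$256$&$-1913625$\\
$3A$&$13$&$13$&$14336000$\\
$3C$&$4$&$4$&$110592000$\\
$4A$&$8$&$0$&$-244944000$\\
$4B$&$4$&$32$&$279936000$\\
$5A$&$6$&$6$&$1003290624$\\
$6A$&$5$&$13$&$-1161216000$\\ \hline
\end{tabular}
\end{table}

The polynomials in $\R[u,v]$ of degree at most $4$ form a space of dimension $9$. On this space, the evaluations at the nine classes satisfy exactly one linear relation, whose coefficients are in the last column. To check this, test first with $M-U$ times $1,U,U^2,M$, and then with the powers of $U$. No coefficient is zero, so we obtain the following.

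\begin{lemma}\label{L:eight}
Any eight of the nine classes impose independent conditions on the polynomials in $\R[u,v]$ of degree at most $4$.
\end{lemma}

Let $p=p(x,y)\in\R[u,v]$ be the multiple of
\[
(U-4)\bigl((U-6)(U-13)(13U+256)-(M-U)(43U+106)\bigr)
\]
which takes the value $1$ at $1A$. In leading terms, $v=-2u^2$ means $M=-U^2$. Hence substitution gives the next lemma.

\begin{lemma}\label{L:p}
The polynomial $p$ has degree $4$. It is nonzero at $1A$ and $2B$, and it vanishes at the other seven classes. Its leading part is nonzero at $(u,v)=(1,-2)$.
\end{lemma}

We also need two facts about invariants.

First, the numbers of independent invariant polynomials of degrees $0,\dots,5$ on the $196883$-dimensional representation of the Monster are $1,0,1,1,2,2$ (by the character table \cite{ATLAS}; cf.\ \cite{No}). Hence every invariant polynomial of degree at most $5$ on $V^\natural_2$ is a polynomial in
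\begin{equation}\label{Eq:inv}
(y|\omega),\quad(y|y),\quad(y|y^2),\quad(y^2|y^2),\quad(y^2|y^3).
\end{equation}
Indeed, the two resulting quartics on $\omega^\perp$ are independent, and so are the two quintics. One sees this by evaluating them on the projections of $e$ and $e+f$ for a pair of class $2B$.

Second, Norton's trace formula expresses $\Tr(R_aR_bR_cR_d)$ on $V^\natural_2$ in terms of products and inner products of $a,b,c,d$ and $\omega$ (\cite{No,Ma}).

\subsection{Conformal blocks}

Let $\Mhat_{g,n}$ be the moduli space of stable $n$-pointed curves of genus $g$ with formal coordinates at the marked points. On $\Mbar_{g,n}$, we write $\lambda$ for the Hodge line bundle, $\psi_i$ for the cotangent lines, and $\Delta_0$ for the divisor of curves with a non-separating node.

Let $V$ be of moonshine type. The coinvariants with $V$ at every marked point form a line bundle $\cL_V$ on $\Mbar_{g,n}$ with first Chern class $12\lambda$. The Picard group is torsion-free, so $\cL_V\cong\lambda^{12}$. For this and the following properties, see \cite{DGT1,DGT2,DGT3} (cf.\ \cite{CC}).
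\begin{enumerate}[(B1)]
\item Each $t\in V^{\otimes n}$ defines a section $\la t\ra_g$ of $\cL_V$ over $\Mhat_{g,n}$, and these sections generate $\cL_V$. Inserting $\vac$ at a new point corresponds to pulling back along the forgetful map, so such points may be added or omitted freely. In genus $0$, the section $\la\vac\ra_0$ is nowhere zero, and $\la t\ra_0/\la\vac\ra_0$ is the usual correlation function.
\item The Virasoro algebra at each marked point acts on local sections by lifting the vector fields of the Virasoro uniformization, and $L(m)\la t\ra_g=\la L(m)t\ra_g$. This defines a twisted logarithmic connection on $\cL_V$, whose twist depends only on the central charge. A section killed by all positive modes, with $L(0)$-eigenvalues $h_1,\dots,h_n$, descends to a section of $\cL_V\otimes\bigotimes_i\psi_i^{h_i}$ on $\Mbar_{g,n}$.
\item Let $s$ be the operation of sewing two marked points of a possibly disconnected curve by $zz'=q$. There is an isomorphism $s^*\cL_V\cong\cL_V[[q]]$ under which
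\[
s^*\la t\ra=\sum_{j\ge0}\la t\otimes\gamma_j\ra q^j.
\]
Here $\gamma_j\in V_j\otimes V_j$ is the tensor dual to $(\cdot|\cdot)$.
\end{enumerate}
Note that $\gamma_1=0$, since $V_1=0$.

\section{Diagrams of width at most $23$}

Let $V$ be of moonshine type. In this section, we compare the tensors of small weight in $V$ and in $V^\natural$.

A \emph{type} is a possibly empty sequence $h=(h_1,\dots,h_n)$ of integers $h_i\ge2$. We set $|h|=\sum h_i$ and $V_h=V_{h_1}\otimes\dots\otimes V_{h_n}$. Factors $V_0=\C\vac$ are omitted from the notation. The \emph{elementary operations} are the following, each tensored with the identity on the remaining factors:
\begin{enumerate}[(i)]
\item a permutation of factors;
\item an operator $L(m)$ on one factor, possibly an omitted factor $V_0$;
\item a \emph{merge} $V_a\otimes V_b\to V_j$, $x\otimes y\mapsto x_{(a+b-j-1)}y$, where $a,b\ge2$ and $j\ge0$;
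\item a \emph{split} $V_j\to V_a\otimes V_b$, which is the adjoint of a merge.
\end{enumerate}

\begin{definition}
A \emph{diagram} is a formal real linear combination of sequences of elementary operations with a common source type and a common target type. Its \emph{width} is the maximum of $|h|$ over all the types $h$ which occur in it. It is \emph{closed} if its source and target are empty.
\end{definition}

A diagram can be evaluated in both $V$ and $V^\natural$. Its adjoint is a diagram of the same width.

\subsection{Comparison of correlation functions}

\begin{lemma}\label{L:theta}
There are isomorphisms $\theta:\cL_V\to\cL_{V^\natural}$ on all the spaces $\Mbar_{g,n}$ which are compatible with forgetting points, with the Virasoro actions and with sewing, and which preserve $\la\vac\ra_0$.
\end{lemma}

\begin{proof}
In genus $0$, the last condition defines $\theta$. It commutes with the Virasoro actions, because the correlation functions of $\omega$ on the sphere depend only on the central charge.

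For $g\ge1$, choose an isomorphism over $\Mbar_g$, or over $\Mbar_{1,1}$, and pull it back. By (B2), the two connections differ by a logarithmic $1$-form on $\Mbar_{g,n}$. This form is zero since $H^1(\mathcal{M}_{g,n},\C)=0$.

Now consider the ratio $s^*\theta/\theta$ defined by (B3). It is a power series in $q$ whose coefficients are functions. It is killed by the Virasoro vector fields at the points which are not sewn. Place one such point on each component. These vector fields then span the tangent space at a smooth curve, including the directions which change the coordinates at the sewn points. So the coefficients are constant. The ratio is also invariant under $(z,q)\mapsto(az,aq)$, and hence it is a constant.

Rescale $\theta$, inductively on $g$, so that this constant is $1$ for non-separating nodes. Then $\theta$ preserves the nonzero vector $\la\vac\ra$ at every curve whose components are all rational. Evaluating at such a curve shows that the constant is also $1$ for separating nodes.
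\end{proof}

We identify the two line bundles by $\theta$. For a type $h$, set
\[
\cN_h=\{(t,t')\in V_h\oplus V^\natural_h\mid\la t\ra_g=\la t'\ra_g\text{ for all }g\le10\}.
\]
The next lemma is the argument of \cite{CC} in small genus.

\begin{lemma}\label{L:vacuum}
We have $\cN_\emptyset=\C(1,1)$.
\end{lemma}

\begin{proof}
Genus $0$ gives $\cN_\emptyset\subset\C(1,1)$. For the converse, let $F_g$ be the difference of the two sections $\la\vac\ra_g$, and assume that the differences in lower genus vanish. By (B3) and $\gamma_1=0$, the section $F_g$ of $\lambda^{12}$ vanishes to order at least $2$ along every boundary divisor.

For $g=1$, this forces $F_1=0$. For $g\ge2$, a nonzero $F_g$ would give an effective divisor of slope at most $6$. But the slope of $\Mbar_g$ is at least $6+12/(g+1)$ for $2\le g\le9$, and it is $7$ for $g=10$ (see \cite{CFM,FP}).
\end{proof}

\begin{proposition}\label{P:K3}
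Let $h=(h_1,\dots,h_n)$ with $n\le10$ and $|h|\le23$. If $(t,t')\in\cN_h$, then $\la t\ra_{11}=\la t'\ra_{11}$.
\end{proposition}

\begin{proof}
We use induction on $|h|$. Set $F=\la t\ra_{11}-\la t'\ra_{11}$. A positive Virasoro mode sends $(t,t')$ into some $\cN_{h'}$ with $|h'|<|h|$, so it kills $F$. By (B2), $F$ is a section of $\lambda^{12}\otimes\bigotimes\psi_i^{h_i}$ on $\Mbar_{11,n}$. By (B3) and the equality in genus $10$, it vanishes to order at least $2$ along $\Delta_0$.

Take a general pencil of hyperplane sections of a general K3 surface of degree $20$ in $\mathbb{P}^{11}$, and mark $n$ of its $20$ base points. This gives a curve $\Gamma$ in $\Mbar_{11,n}$. The members of the pencil are irreducible and the marked sections are $(-1)$-curves, so
\[
\lambda\cdot\Gamma=12,\qquad\Delta_0\cdot\Gamma=84,\qquad\psi_i\cdot\Gamma=1
\]
(see \cite[Section 1]{CFM} for the first two numbers). Therefore
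\[
\Bigl(12\lambda-2\Delta_0+\sum h_i\psi_i\Bigr)\cdot\Gamma=|h|-24<0,
\]
and $F$ vanishes on $\Gamma$.

A general curve of genus $11$ is a hyperplane section of such a surface \cite{MM}. Ten general points on it lie on a general canonical divisor, which is the base locus of a pencil as above. Hence the curves $\Gamma$ cover a dense subset of $\Mbar_{11,n}$ (cf.\ \cite{Lo}), and $F=0$.
\end{proof}

\begin{theorem}\label{T:transfer}
A closed diagram of width at most $23$ has the same value in $V$ and in $V^\natural$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:vacuum}, it suffices to show that an elementary operation from $h$ to $h'$ maps $\cN_h$ into $\cN_{h'}$ whenever $|h|,|h'|\le23$. This is clear for (i) and (ii). Let $(t,t')\in\cN_h$, and let $C$ be a curve of genus $g\le10$.

For a merge, put the two factors to be merged at the points $1$ and $0$ of a sphere, and sew its point $\infty$ to $C$. The resulting curve has genus $g$. By (B3), the coefficient of $q^j$ in $\la t\ra_g$ is the correlation function of the merged tensor on $C$. The same holds for $t'$.

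For a split, put the factor to be split at the point $\infty$ of a sphere, and sew its points $1$ and $0$ to $C$. The resulting curve has genus $g+1\le11$. The coefficient of $q_1^aq_2^b$ in $\la t\ra_{g+1}$ is the correlation function of the split tensor on $C$. Since $|h'|\le23$, the type $h'$ has at most $11$ entries, and so $h$ has at most $10$. By Proposition \ref{P:K3}, we have $\la t\ra_{g+1}=\la t'\ra_{g+1}$.
\end{proof}

\subsection{The unitary case}

From now on, we assume that $V$ is unitary. We work with the positive-definite real forms of $V$ and $V^\natural$, except when we speak of complex zeros and of the Ising vectors obtained from them.

\begin{lemma}\label{L:unitary}\
\begin{enumerate}[{\rm (1)}]
\item If a diagram with empty source and width at most $23$ vanishes in $V^\natural$, then it vanishes in $V$.
\item Consider a family of diagrams with a common source and width at most $W$. There is one diagram of width at most $W$ which gives the orthogonal projection onto their common kernel, both in $V$ and in $V^\natural$. The same holds for the projection onto the image of a diagram of width at most $W$.
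\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $Y$ is the diagram, apply Theorem \ref{T:transfer} to $Y^*Y$.

(2) Finitely many members $Y_i$ of the family cut out the common kernel in both VOAs. The operator $H=\sum Y_i^*Y_i$ is self-adjoint and has this kernel. Apply to $H$ a polynomial which is $1$ at $0$ and vanishes at the nonzero eigenvalues of $H$ in both VOAs. The image of $Y$ is the orthogonal complement of the kernel of $Y^*$.
\end{proof}

\begin{remark}\label{R:gate}
Insertion of $\omega$, pairing with $\omega$, the product of $B$, the form on $B$, and their adjoints are elementary operations. The map
\[
B\otimes B\to B\otimes B,\qquad a\otimes b\mapsto R_aR_b,
\]
is a diagram of width $4$. Indeed, \eqref{Eq:V4} and the same formula with $c$ and $d$ exchanged can be solved for $(ac|bd)$.
\end{remark}

\section{Polynomial relations of Ising vectors}

In this section, $B$ is the Griess algebra of $V$ or of $V^\natural$. The variable $y$ runs over the affine hyperplane $(y|\omega)=1/4$ of $B$, and $R=R_y$.

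Let $P_d$ be the space of polynomial functions of degree at most $d$ on this hyperplane. Homogenizing with $4(y|\omega)$, we identify both $P_d$ and its dual $P_d^*$ with $\Sym^dB\subset B^{\otimes d}$. Evaluation at $y$ is then the tensor $y^{\otimes d}$, and the restriction $\pi:P_d^*\to P_{d-1}^*$ is contraction with $4\omega$. Statements about vector-valued polynomials are understood componentwise.

\subsection{Cubic relations}

We consider trilinear forms in $a,b,c\in B$ which depend on $y$. Set $C_{ijk}=((R^ia)(R^jb)|R^kc)$, and
\begin{gather*}
D_1=(y|a)(Rb|Rc),\quad D_2=(y|b)(Ra|Rc),\quad D_3=(y|c)(Ra|Rb),\\
D_0=(y|a)(y|b)(y|c).
\end{gather*}
We call the following twenty forms \emph{basic}: the ten forms $C_{ijk}$ with $i+j+k\le2$; the nine forms obtained from $(y|a)(b|R^kc)$, $0\le k\le2$, by permuting $a,b,c$; and $D_0$.

\begin{lemma}\label{L:basic}
For $y\in\cE$, the basic forms are linearly independent, and
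\begin{align}
R(R-\tfrac12)(R-\tfrac1{16})&=\tfrac{93}{4}\,y\otimes y,\label{Eq:C300}\\
C_{210}&=11D_1-D_2-D_3+22D_0+\cdots,\label{Eq:C210}\\
C_{111}&=5(D_1+D_2+D_3)+34D_0+\cdots.\label{Eq:C111}
\end{align}
Here the dots stand for fixed combinations of basic forms of degree at most $2$ in $y$.
\end{lemma}

\begin{proof}
Equation \eqref{Eq:C300} follows from the spectrum of $R$. Let $a,b,c$ be eigenvectors with eigenvalues $H_1/16$, $H_2/16$, $H_3/16$. Every function on the ten ordered triples \eqref{Eq:fusion} is given by a unique polynomial of degree at most $2$. For $H_1^2H_2$ and $H_1H_2H_3$, these polynomials are
\begin{gather*}
-4H_1+\tfrac14H_1^2-\tfrac34(H_2-H_3)^2+5H_1(H_2+H_3)+(H_2-H_3)(\tfrac92H_1-4),\\
\tfrac14(H_1^2+H_2^2+H_3^2)-\tfrac12(H_1H_2+H_1H_3+H_2H_3).
\end{gather*}
After subtracting the corresponding forms, what remains is supported on triples in which one vector is a multiple of $y$. If $a=y$, then $(ab|c)=(b|Rc)$. So the remainder is a combination of the other ten basic forms. Its coefficients are found by evaluating at the permutations of $(32,H,H)$ for $H=0,1,8$, and then at $(32,32,32)$. The same evaluations prove the independence.
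\end{proof}

\begin{definition}
The \emph{defining relations} are the quadratic polynomial $y^2-2y$ and three cubic polynomials: $\chi(y)$, and the differences of the two sides of \eqref{Eq:C300} and of \eqref{Eq:C210}. Let $J_d\subset P_d$ be the sum of the spaces $rP_{d-k}$, where $r$ runs over the components of the defining relations and $k\in\{2,3\}$ is the degree of the relation.
\end{definition}

Pairing $y^2-2y$ with $\omega$ shows that $(y|y)-1/4\in J_2$. So the complex zeros of the defining relations are Ising vectors. Let $N_d\subset P_d^*$ be the annihilator of $J_d$.

\begin{lemma}\label{L:width}
A defining relation of degree $k$ is obtained by applying a diagram of width $2k$ to $y^{\otimes k}$. The orthogonal projection of $B^{\otimes d}$ onto $N_d$ is a diagram of width $2d$.
\end{lemma}

\begin{proof}
In each term, first pair the unused factors with $4\omega$. The terms of $y^2-2y$ and of $\chi(y)$ then need only merges and $L(-1)$. The remaining terms are obtained from Remark \ref{R:gate}, with total weight at most $6$ at every stage. For example, $C_{210}$ is obtained by applying $a\otimes b\mapsto R_aR_b$ twice. The second assertion follows from Lemma \ref{L:unitary} (2).
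\end{proof}

\begin{lemma}\label{L:Ward}
Consider the genus zero correlation functions of $a,b,c,\vac$ to which at most three modes of $y$, and any number of operators $L(-1)$, have been applied. Let $\Phi$ be a fixed linear combination of these and of the basic forms. If $\Phi$ vanishes in $V^\natural$ for $y\in\cE$, then $\Phi\in J_3$, both for $V$ and for $V^\natural$. In particular, \eqref{Eq:C111} holds modulo $J_3$.
\end{lemma}

\begin{proof}
By \eqref{Eq:comm}, the modes of $y$ satisfy the Virasoro relations modulo $J_2$. On $B$, we have $y(0)=R$, $y(1)=0$ and $y(2)=(y|\cdot)\vac$. The Ward identities for the field of $y$ therefore express each of our correlation functions, modulo $J_3$, in terms of the basic forms and the $C_{ijk}$ with $i+j+k=3$. The coefficients do not depend on the VOA. By \eqref{Eq:C300} and \eqref{Eq:C210}, all these cubic $C_{ijk}$ other than $C_{111}$ reduce to basic forms.

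Apply this to $\chi(y)\in J_3$, inserted at a point $\zeta$, with $a,b,c$ at $z_1,z_2,z_3$. The coefficient of $C_{111}$ is $64\cdot6\,\varphi_1\varphi_2\varphi_3$, where
\[
\varphi_1=\frac{(z_1-z_2)(z_1-z_3)}{(\zeta-z_1)^2(\zeta-z_2)(\zeta-z_3)}
\]
and $\varphi_2,\varphi_3$ are obtained by symmetry. This coefficient is nonzero, so $C_{111}$ also reduces to basic forms.

Thus $\Phi$ is congruent to a combination of basic forms with the same coefficients in both VOAs. These coefficients are zero by Lemma \ref{L:basic}.
\end{proof}

\begin{proposition}\label{P:wedge}
Set $Q=y_{(-1)}y$. There are a linear map $\Phi_0$ and bilinear maps $\Phi_1,\Phi_2$, with values in $B\otimes B$, such that for all $x\in B$,
\[
y\wedge(yx)-\Phi_0(w)-\Phi_1(y,w)-\Phi_2(Q,w)\in J_3,\qquad\text{where }w=w(y,x).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{L:Ward}, it suffices to show that, for $y\in\cE$, the operator $y\wedge(yx)=[y\otimes y,R_x]$ is a fixed combination of the skew-symmetric parts of
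\[
w(0),\quad y(0)w(0),\quad Q(0)w(0),\quad w(1)y(-1),\quad w(1)Q(-1)
\]
on $B$. On $B$, we have
\[
Q(0)=R^2+2R+2y\otimes y,\qquad Q(-1)=y(-1)(2R+1+2y\otimes y).
\]
Let $Rx=hx$, and consider the block of an operator from the $j$-eigenspace of $R$ to the $i$-eigenspace. Set $d=i-j$. Let $\varepsilon_i$ be the eigenvalue of $y\otimes y$, namely $1/4$ if $i=2$ and $0$ otherwise, and set $i'=i+\varepsilon_i$. By the commutator formula, on this block
\[
w(0)=dR_x,\qquad w(1)y(-1)=-(d-h)(d-1+\tfrac h2)R_x.
\]
All the skew-symmetric operators in question vanish on the blocks with $d=0$. On the other blocks, the five skew-symmetric parts span the same space as $dR_x$ times the functions
\begin{gather*}
1,\qquad h,\qquad i+j,\qquad i^2+j^2+2\varepsilon_i+2\varepsilon_j,\\
\Bigl(d^2+h-\tfrac{h^2}{2}\Bigr)\frac{i'-j'}{d}+\Bigl(1+\tfrac h2\Bigr)(i'+j').
\end{gather*}
By \eqref{Eq:fusion}, the triples $(i,j;h)$ with $i>j$ which can occur are
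\[
(\tfrac12,0;\tfrac12),\quad(2,\tfrac12;\tfrac12),\quad(\tfrac1{16},0;\tfrac1{16}),\quad(\tfrac12,\tfrac1{16};\tfrac1{16}),\quad(2,\tfrac1{16};\tfrac1{16}).
\]
Subtract the values at the first triple from those at the second, and the values at the third triple from those at the last two. This removes the functions $1$ and $h$. The other three functions give the matrix
\[
\begin{pmatrix}2&1/2&2\\ 9/2&1/4&9/2\\ 21/4&45/64&105/16\end{pmatrix},
\]
whose determinant is $-147/64$. So the five functions span all functions on the five triples, and the assertion follows.
\end{proof}

\subsection{Relations with a fixed Ising vector}

In this subsection, we work in $V^\natural$ and fix $e\in\cE$. We regard $u$, $v$ and $p$ as functions of $y$, with $x=e$. For $a\in B$, let $a_0,a_1,a_2$ be its components for the eigenvalues $0,\frac12,\frac1{16}$ of $R_e$. Thus $y=4ue+y_0+y_1+y_2$.

\begin{proposition}\label{P:Sakuma}\
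\begin{enumerate}[{\rm (1)}]
\item $J_5$ contains a polynomial in $u,v$ of degree $5$ with leading part $u^3(v+2u^2)$.
\item Both $p\,y_1$ and $p\,y_2$ belong to $J_6$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this subsection. A \emph{word} is a vector or scalar formed from $e$ and $y$ by products, inner products and linear combinations. Its degree is its degree in $y$. For words $F,G$ of degree $d$, we write $F\equiv G$ if $F-G$ is the sum of an element of $J_d$ and a word of degree less than $d$. Such congruences may be multiplied by words.

Set
\begin{gather*}
n=(y_1|y_1),\quad\beta=y_0y_1,\quad\gamma=y_1y_2,\quad y^+=y-y_2,\\
g=Re=8ue+\tfrac12y_1+\tfrac1{16}y_2,\quad k=Rg,\quad z=Ry_1.
\end{gather*}
The components of $y^2\equiv0$ give
\begin{gather*}
(y_2|y_2)\equiv-128u^2-8n,\qquad y_0^2\equiv-(y_1^2)_0-(y_2^2)_0,\\
(y_2^2)_1\equiv-2\beta-4uy_1,\qquad y^+y_2\equiv0.
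\end{gather*}
Hence
\begin{equation}\label{Eq:deg2}
v\equiv\tfrac{31}2u^2+\tfrac7{32}n,\qquad k_1\equiv\tfrac{19}4uy_1+\tfrac38\beta,\qquad k_2\equiv\tfrac12(uy_2+\gamma).
\end{equation}
Also $z_1=2uy_1+\beta$ and $z_2=\gamma$. Comparing components, we find
\begin{equation}\label{Eq:gg}
g^2-\tfrac1{16}k-\tfrac7{32}z\equiv124u^2e+\tfrac{77}{12}uy_1+\tfrac7{32}uy_2-\tfrac23k_1-\tfrac38k_2.
\end{equation}
Modulo $J_2$, every scalar word of degree at most $2$ is a polynomial in $u,n$. By \eqref{Eq:deg2}, we may pass freely between polynomials in $u,n$ and in $u,v$. Note that $v+2u^2\equiv\frac7{32}(n+80u^2)$.

\begin{lemma}\label{L:deg3}
We have
\begin{align}
8u\beta&\equiv3(n+32u^2)y_1,&y_0\beta&\equiv-8u\beta+180u^2y_1,\label{Eq:half}\\
y_2\beta&\equiv30u\gamma-(60u^2+\tfrac{15}4n)y_2,&y^+\gamma&\equiv-96u\gamma+12(n+40u^2)y_2,\label{Eq:sixteenth}\\
(y_1|\beta)&\equiv-30u(n+32u^2).\label{Eq:scalar}
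\end{align}
Moreover, let $a$ be a vector word of degree $d\le3$. Modulo $J_d$, the component $a_1$ is a combination of $y_1,\beta$, and $a_2$ is a combination of $y_2,\gamma$. The coefficients are polynomials in $u,n$, and all terms have degree at most $d$.
\end{lemma}

\begin{proof}
By \eqref{Eq:C300}, we have $Rk\equiv0$. Substituting $e$ for two of the three vectors in \eqref{Eq:C210} and \eqref{Eq:C111} gives
\begin{gather}
gk\equiv R(ek)\equiv10uk+(22u^2-v)y,\label{Eq:gk}\\
R^2(eg)\equiv(11v+22u^2)y-2uk,\qquad R(g^2)\equiv10uk+(5v+34u^2)y.\notag
\end{gather}
We have $eg=\frac1{16}g+\frac{31}2ue+\frac7{32}y_1$ and $ek=8ve+\frac12k_1+\frac1{16}k_2$. We also have $Ry_2=16k-128ug-8z$. Applying $R$ to \eqref{Eq:gg} and solving, we obtain
\begin{equation}\label{Eq:R}
\begin{split}
Rz&\equiv11(n+80u^2)y-80uk,\\
Rk_1&\equiv36uk-(18u^2+\tfrac98n)y-(360u^2+\tfrac92n)g-2uz,\\
Rk_2&\equiv-128uk+(248u^2+\tfrac{11}2n)y+(896u^2+8n)g+16uz.
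\end{split}
\end{equation}
Pairing the first line with $e$ gives $(y_1|k)\equiv-360u^3-\frac{13}2un$, which proves \eqref{Eq:scalar}. By \eqref{Eq:fusion}, the other two lines have the components
\begin{equation}\label{Eq:comp}
\begin{aligned}
(Rk_1)_1&=2uk_1+y_0k_1&&\equiv\tfrac{23}2u\beta-(31u^2+\tfrac{27}8n)y_1,\\
(Rk_2)_1&=(y_2k_2)_1&&\equiv-32u\beta+(120u^2+\tfrac{19}2n)y_1,\\
(Rk_1)_2&=y_2k_1&&\equiv16u\gamma-(\tfrac{45}2u^2+\tfrac{45}{32}n)y_2,\\
(Rk_2)_2&=y^+k_2&&\equiv-48u\gamma+(240u^2+6n)y_2.
\end{aligned}
\end{equation}
The last two lines give \eqref{Eq:sixteenth}. From $Rk\equiv0$, we get
\begin{equation}\label{Eq:Rk}
y_1(k-k_1-k_2)\equiv-(Rk_1)_1-(Rk_2)_1,\qquad y_2(k-k_2)\equiv-(Rk_2)_2.
\end{equation}
Therefore
\begin{align*}
(gk)_1&\equiv4uk_1-\tfrac12(Rk_1)_1-\tfrac7{16}(Rk_2)_1,\\
(gk)_2&\equiv\tfrac12uk_2+\tfrac12y_1k_2-\tfrac1{16}(Rk_2)_2.
\end{align*}
Comparison with \eqref{Eq:gk} gives the first relation in \eqref{Eq:half}, and
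\begin{equation}\label{Eq:y1k2}
y_1k_2\equiv\tfrac72u\gamma+(\tfrac{105}2u^2+\tfrac5{16}n)y_2.
\end{equation}
The first line of \eqref{Eq:comp} gives $y_0\beta\equiv16u\beta-(108u^2+9n)y_1$. The second relation in \eqref{Eq:half} follows.

It remains to prove the last assertion. It is clear for $d\le2$. A vector word of degree $2$ is congruent to a combination of $k_0,k_1,k_2,z_0$ and of scalar multiples of $e,y_0,y_1,y_2$. The images of $k_0,k_1,k_2,z_0$ under $R$ are known from \eqref{Eq:R} and $Rk\equiv0$. Their components, together with \eqref{Eq:y1k2}, give the required components of all the products of these four vectors with $y_0,y_1,y_2$.
\end{proof}

\begin{lemma}\label{L:deg5}
There are polynomials $F_4,F_5,G_1,G_2$ in $u,n$ such that $F_4\in J_4$, $F_5\in J_5$ and $G_iy_i\in J_5$. Their leading parts are $n+80u^2$ times
\[
n+32u^2,\qquad u^3,\qquad n+\tfrac{16}3u^2,\qquad n-8u^2,
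\]
respectively.
\end{lemma}

\begin{proof}
Pair the first relation in \eqref{Eq:half} with $y_1$, and use \eqref{Eq:scalar}. This gives $F_4$. Next, pair the same relation with $\beta$, and use
\[
(\beta|\beta)=(y_1|y_0\beta)\equiv u^2(420n+7680u^2).
\]
We obtain a polynomial in $J_5$ with leading part
\[
8u^3(420n+7680u^2)+90u(n+32u^2)^2.
\]
Subtracting $90uF_4$ leaves the leading part $-960u^3(n+80u^2)$. This gives $F_5$.

By Lemma \ref{L:deg3}, the exact forms of \eqref{Eq:half} modulo $J_3$ are
\[
ny_1=a_2y_1+a_1\beta,\qquad y_0\beta=b_2y_1+b_1\beta,
\]
where $a_2,a_1,b_2,b_1$ now denote polynomials in $u$ with leading terms $-32u^2$, $\frac83u$, $180u^2$, $-8u$. Multiply the first equation by $y_0$ and eliminate $\beta$. This shows that we may take
\[
G_1=(n-a_2-a_1b_1)(n-a_2)-a_1^2b_2.
\]

For $G_2$, we need two relations of degree $4$. Multiplying the first relation in \eqref{Eq:half} by $y_2$ gives
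\begin{equation}\label{Eq:r4}
(48u^2-n)\gamma\equiv10u(n+16u^2)y_2.
\end{equation}
Next, \eqref{Eq:C210} with $a=e$ and $c=y_1$ gives
\begin{align*}
R(ky_1)&\equiv11uRz-(y_1|k)y-nk+22uny\\
&\equiv u(10040u^2+\tfrac{299}2n)y-(880u^2+n)k.
\end{align*}
On the other hand, $y_1k_1=Rk_1-(Rk_1)_1-(Rk_1)_2$. So \eqref{Eq:R}--\eqref{Eq:y1k2} give
\begin{align*}
ky_1&\equiv Rk_1+9u\beta-(58u^2+\tfrac{11}4n)y_1-\tfrac{25}2u\gamma+(75u^2+\tfrac{55}{32}n)y_2,\\
R^2k_1&\equiv-(200u^2+\tfrac92n)k-22u(n+80u^2)y.
\end{align*}
By \eqref{Eq:sixteenth}, it follows that
\[
(R(ky_1))_2\equiv(1312u^2-5n)\gamma-u(8400u^2+208n)y_2.
\]
Comparing the two expressions and using \eqref{Eq:r4}, we obtain
\begin{equation}\label{Eq:r4b}
64u^2\gamma\equiv u(720u^2+13n)y_2.
\end{equation}

Now multiply \eqref{Eq:r4} by $y^+$, and use \eqref{Eq:sixteenth} and \eqref{Eq:r4} again. The leading part of the result is $-12(n+80u^2)(n-8u^2)y_2$. By Lemma \ref{L:deg3}, its lower terms are polynomial multiples of $y_2$ and $\gamma$ of degree at most $4$. We remove $u^2\gamma$ and $n\gamma$ by \eqref{Eq:r4} and \eqref{Eq:r4b}. Thus
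\[
G_2y_2+\ell(u)\gamma\in J_5,
\]
where $G_2$ has the required leading part and $\deg\ell\le1$.

Evaluate this at $y=f\in\cE$ with $\tau_e\tau_f$ of class $5A$ or $6A$. The four vectors $f$, $\tau_ef$, $\tau_fe$, $\tau_e\tau_fe$ are distinct, and they are linearly independent by Table \ref{Table:pairs}. So $f_2$ and $(\tau_fe)_2$ are independent. Since $\tau_fe$ is a combination of $e,f,g,k$, both lie in the span of $y_2$ and $\gamma$. Hence $y_2$ and $\gamma$ are independent at $f$. Thus $\ell$ has two distinct zeros, and $\ell=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Sakuma}]
The polynomial $F_5$ gives (1). For (2), fix $i\in\{1,2\}$. For $f\in\cE$, we have
\[
(f_2|f_2)=\tfrac12(\tfrac14-2^{-10}M),\qquad(f_1|f_1)=4u-16u^2-\tfrac18(f_2|f_2).
\]
By Table \ref{Table:pairs}, $f_1=0$ exactly for $1A,2B,3C$, and $f_2=0$ exactly for $1A,2A,2B$. In both cases, these three classes have distinct values of $u$.

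Let $W$ be the space of polynomials of degree at most $4$ which vanish at the six classes with $f_i\neq0$. It has dimension $3$ by Lemma \ref{L:eight}, and it contains $p$, $F_4$ and $G_i$. By Lemma \ref{L:deg5}, there is a constant $\alpha\neq0$ such that
\[
r=F_5+\alpha u(G_i-F_4)
\]
has degree at most $4$. Then $ry_i\in J_6$, and so $r\in W$.

Suppose that $r$ is a combination of $F_4$ and $G_i$. Since $F_4$ and $F_5$ vanish at all nine classes, so does $(\alpha u-\alpha')G_i$ for some constant $\alpha'$. Hence $G_i$ vanishes at eight classes at least. By Lemma \ref{L:eight}, it is a multiple of $F_4$. This contradicts Lemma \ref{L:deg5}.

Therefore $F_4,G_i,r$ span $W$, and $py_i\in J_6$.
\end{proof}

\section{Existence of Ising vectors}

In this section, we prove that $V$ contains two commuting Ising vectors. The spaces $P_d$ and $J_d$ refer to $V$ unless we say otherwise. Let $\mathcal{Q}\subset P_2$ be the span of the components of $y_{(-1)}y$. For functionals $X$ and $X'$, the functional $X\otimes X'$ applies $X$ in the variable $x$ and $X'$ in the variable $y$.

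\subsection{A functional of degree $11$}

\begin{proposition}\label{P:E}
There exists $E\in P_{11}^*$ with $E(1)=1$ which has the following properties.
\begin{enumerate}[{\rm (1)}]
\item $E(J_{11})=0$.
\item Let $\varphi\in P_6$. If $E(\varphi P_4)=0$, then $E(\varphi\mathcal{Q}P_3)=0$.
\item Let $\xi\in P_5^*$ vanish on $J_6\cap P_5$, and let $\varphi\in P_4$. Then $E\otimes\xi$ kills the product of $\varphi(x)$ with each of
\[
p\cdot(xy-8ux),\qquad p\cdot(x(xy)-2xy),\qquad p\cdot w(x,y).
\]
\item Let $F\in\R[u,v]$ have degree at most $5$, and apply $E$ to $F$ in one variable. The result is congruent modulo $J_5$ to the average of $F$ over $\cE\times\cE$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a diagram a \emph{test} if it has source $B^{\otimes11}$, has width at most $23$, and kills $e^{\otimes11}$ in $V^\natural$ for every $e\in\cE$. By Lemma \ref{L:unitary} (2), the projection $\Pi$ onto the common kernel of all tests is a diagram of width at most $23$.

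In $V^\natural$, this kernel contains $e^{\otimes11}$, which is not orthogonal to $\omega^{\otimes11}$. Hence $(\Pi\omega^{\otimes11}|\omega^{\otimes11})>0$ in $V^\natural$. By Theorem \ref{T:transfer}, this number has the same value in $V$.

Let $E$ be the multiple of $\Pi\omega^{\otimes11}$ whose inner product with $(4\omega)^{\otimes11}$ is $1$. It is killed by every test. In particular, it is a symmetric tensor, so $E\in P_{11}^*$ and $E(1)=1$. Property (1) follows from Lemma \ref{L:width}.

(2) Set $Z=N_5\cap\ker\pi$. The projection $\Pi_Z$ onto $Z$ has width $10$. Let $\mu$ merge the first two factors of $B^{\otimes5}$ into $V_4$. In $V^\natural$, for $\xi\in Z$ and $e\in\cE$, equation \eqref{Eq:V4} and Proposition \ref{P:Sakuma} (1) give
\[
(\xi|\mu^*\mu e^{\otimes5})=\xi\bigl(u^3(v+2u^2)\bigr)=0.
\]
So $\Pi_Z\mu^*\mu$, tensored with the identity on six more factors, is a test. In $V$, the functional $\xi=E(\varphi\,\cdot\,)\in P_5^*$ therefore satisfies $\Pi_Z\mu^*\mu\xi=0$. If $\xi$ vanishes on $P_4$, then $\xi\in Z$ by (1). Hence $(\mu\xi|\mu\xi)=0$, and $\mu\xi=0$.

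(3) The annihilator of $J_6\cap P_5$ is $\pi N_6$. By Lemmas \ref{L:unitary} and \ref{L:width}, the projection $\Pi'$ of $B^{\otimes5}$ onto $\pi N_6$ has width $12$.

Regard each of the three polynomials as a map which sends a tensor power of $x$ to a vector-valued polynomial in $y$. By Remark \ref{R:gate}, the first two are diagrams $B^{\otimes6}\to B^{\otimes5}\otimes B$ of width $12$. The third is a diagram $B^{\otimes5}\to B^{\otimes5}\otimes V_3$ of width $13$. Follow each of them by $\Pi'$. The composites have width at most $15$, and by Proposition \ref{P:Sakuma} (2) they vanish for $x\in\cE$.

Starting from $B^{\otimes11}$, keep four factors for $\varphi$, pair the superfluous factors with $4\omega$, and then apply one of these composites. The width is at most $8+15=23$, so we obtain a test. This proves (3).

(4) The polynomial in question is given by a diagram with empty source and width at most $23$. In $V^\natural$, it is invariant under the Monster, so it is a polynomial in the expressions \eqref{Eq:inv}. By Lemma \ref{L:unitary} (1), the same formula holds in $V$. So it is congruent modulo $J_5$ to a constant, which is the same for both VOAs.

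We compute this constant in $V^\natural$. There $E$ is invariant, and every invariant element of $P_5$ is constant modulo $J_5$. Hence $E$ agrees on $P_5$ with the average over $\cE$, and (4) follows.
\end{proof}

Set
\[
I=\{r\in P_5\mid E(rP_5)=0\}.
\]
By Proposition \ref{P:E} (1), we have $J_6\cap P_5\subset I$. For $d\ge5$, we call $X\in P_d^*$ \emph{admissible} if $X(IP_{d-5})=0$. An admissible functional kills $J_d$. If $X\in P_d^*$ is admissible and $\varphi\in P_{d-5}$, then $X(\varphi\,\cdot\,)\in P_5^*$ is admissible. The restriction of $E$ to $P_{10}$ is admissible.

Set
\[
\delta(x,y)=4|\cE|\,u\,p,\qquad\kappa(x,y)=\tfrac12|\cE|\,p\cdot xy.
\]
Both are symmetric in $x,y$ and have degree $5$ in each variable, and $4(\kappa|\omega)=\delta$. By Lemma \ref{L:p}, the average of $\delta$ over $\cE\times\cE$ is $1$.

\begin{lemma}\label{L:adm}\
\begin{enumerate}[{\rm (1)}]
\item There is a constant $c_0\neq0$ with the following property. If $X,X'\in P_d^*$ are admissible and vanish on $P_{d-1}$, then $(X\otimes X')(\delta u^{d-5})=c_0(X|X')$.
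\item Let $d\ge9$ and $\varphi\in P_{d-6}$. Modulo $IP_{d-5}$ in the variable $y$, each component of $\varphi(y)\,y\wedge\kappa$ is a sum of components of polynomials $\varphi'(y)\,p\,w(x,y)$ with $\varphi'\in P_{d-5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $I^+=\{r\in P_5\mid E(rP_6)=0\}\subset I$. Passing to annihilators in Proposition \ref{P:E} (2), we obtain
\begin{equation}\label{Eq:Qred}
\mathcal{Q}P_3\subset P_4+I^+.
\end{equation}

(1) The functional $X$ kills $\mathcal{Q}P_{d-2}$ by \eqref{Eq:Qred}. It also kills $x^2P_{d-2}$, since $x^2-2x\in J_2$. By \eqref{Eq:V4},
\[
v=(x_{(-1)}x|y_{(-1)}y)-(x^2|y^2)-2u^2.
\]
So we may replace $\delta$ by its leading part, and then $v$ by $-2u^2$. Now use $(X\otimes X')(u^d)=(X|X')$ and Lemma \ref{L:p}.

(2) First let $\varphi\in P_3$. Multiply the relation in Proposition \ref{P:wedge} by $\varphi$, and use \eqref{Eq:Qred} to replace $\varphi Q$ by a polynomial of degree at most $4$. We obtain a linear map $\Psi(y):V_3\to B\otimes B$, of degree at most $4$ in $y$, such that for all $x$,
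\[
\varphi(y)\,y\wedge(yx)-\Psi(y)w(y,x)\in J_6+I^+P_1.
\]
The left side has degree at most $5$ in $y$, and $E$ kills $(J_6+I^+P_1)P_5$. Hence the left side lies in $I$. Multiplying by $p$ and by $P_{d-9}$ gives the assertion.
\end{proof}

\subsection{Convolution}

\begin{lemma}\label{L:conv}
Let $X\in P_{10}^*$ be admissible. There is an admissible $E*X\in P_{10}^*$ such that
\[
(E*X)(\varphi\varphi')=(E\otimes X)\bigl(\delta\,\varphi(x)\varphi'(y)\bigr)\qquad\text{for all }\varphi,\varphi'\in P_5.
\]
It agrees with $X$ on $P_5$.
\end{lemma}

\begin{proof}
The right side defines a tensor in $\Sym^5B\otimes\Sym^5B$. This tensor is totally symmetric provided that $E\otimes X$ kills $\delta\,\varphi(x)\varphi'(y)\,x\wedge y$ for all $\varphi,\varphi'\in P_4$.

Now $\delta x-\kappa$ is a multiple of the first polynomial in Proposition \ref{P:E} (3). So we may replace $\delta\,x\wedge y$ by $\kappa\wedge y$. The result is killed by Lemma \ref{L:adm} (2) and the third polynomial in Proposition \ref{P:E} (3). Thus $E*X$ exists.

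It is admissible, as one sees by taking $\varphi'\in I$. The last assertion follows by taking $\varphi=1$ and using Proposition \ref{P:E} (4).
\end{proof}

Fix a basis $\{m_i\}$ of $P_5$. Let $T$ be the symmetric matrix $(E(m_im_j))$, and write $\delta=\sum D_{ij}m_i(x)m_j(y)$.

\begin{proposition}\label{P:idem}
We have $E*E=E$ on $P_{10}$, that is, $TDT=T$.
\end{proposition}

\begin{proof}
Set $E_0=E|_{P_{10}}$ and $E_{a+1}=E*E_a$. Each $E_a$ is admissible, agrees with $E$ on $P_5$, and has the matrix $(TD)^aT$. Multiplying matrices, we obtain
\[
(E_a\otimes E_b)(\delta u^j)=E_{a+b+1}\bigl((y|y)^j\bigr)=4^{-j}\qquad(0\le j\le5).
\]
Hence $X=E_1-E_0$ satisfies $(X\otimes X)(\delta u^j)=0$ for $0\le j\le5$.

We know that $X$ vanishes on $P_5$. Suppose that it vanishes on $P_{d-1}$, where $6\le d\le10$. By Lemma \ref{L:adm} (1), its restriction to $P_d$ has norm zero, and so it vanishes on $P_d$. Therefore $X=0$.
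\end{proof}

The next proposition improves the third relation in Proposition \ref{P:E} (3) by one degree. This gain allows us to extend $E$.

\begin{proposition}\label{P:pw}
If $\xi,\xi'\in P_5^*$ are admissible, then $(\xi\otimes\xi')(p\,w(x,y))=0$.
\end{proposition}

\begin{proof}
The admissible elements of $P_5^*$ are exactly the functionals $E(\varphi\,\cdot\,)$ with $\varphi\in P_5$. Let $W_\alpha$ be the matrices of the components of $p\,w(x,y)$ in an orthonormal basis of $V_3$. We must show that $Z_\alpha=TW_\alpha T$ is zero.

As a bilinear form on $P_5$, the matrix $Z_\alpha$ vanishes if either argument lies in $I$. By Proposition \ref{P:E} (3) and the skew-symmetry of $w$, it also vanishes if either argument lies in $P_4$. Hence Lemma \ref{L:adm} (1) applies to both of its tensor factors. Together with Proposition \ref{P:idem} and \eqref{Eq:V3}, this gives
\begin{align*}
c_0^2\sum_\alpha(Z_\alpha|Z_\alpha)&=\sum_\alpha\Tr(Z_\alpha DZ_\alpha^{\mathsf T}D)=\sum_\alpha\Tr(W_\alpha TW_\alpha^{\mathsf T}T)\\
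&=(E\otimes E)\bigl(p^2(w|w)\bigr)=(E\otimes E)\bigl(p^2(4u-v)\bigr).
\end{align*}
Finally, take the inner product of the second polynomial in Proposition \ref{P:E} (3) with $p\cdot y$, which has degree $4$ in $x$ and $5$ in $y$. We obtain
\[
0=(E\otimes E)\bigl(p^2(v-2(x|y^2))\bigr)=(E\otimes E)\bigl(p^2(v-4u)\bigr).
\]
Therefore every $Z_\alpha$ is zero.
\end{proof}

\begin{proposition}\label{P:extend}
For every $d\ge10$, there is an admissible functional on $P_d$ which agrees with $E$ on $P_5$.
\end{proposition}

\begin{proof}
For $d=10$, take $E$. Suppose that $X\in P_d^*$ has been constructed. Define a tensor $X^+\in\Sym^{d-5}B\otimes B\otimes\Sym^5B$ by
\[
X^+(\varphi,b,\varphi')=(X\otimes E)\bigl((\kappa|b)\,\varphi(x)\varphi'(y)\bigr),
\]
where $\varphi\in P_{d-5}$, $b\in B$ and $\varphi'\in P_5$.

By Proposition \ref{P:pw}, $X\otimes E$ kills $p\,w(x,y)\varphi(x)\varphi'(y)$ for all such $\varphi,\varphi'$. Apply Lemma \ref{L:adm} (2) in each variable. It follows that $X\otimes E$ kills
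\begin{align*}
&\varphi(x)\varphi'(y)\,x\wedge\kappa&&(\varphi\in P_{d-6},\ \varphi'\in P_5),\\
&\varphi(x)\varphi'(y)\,y\wedge\kappa&&(\varphi\in P_{d-5},\ \varphi'\in P_4).
\end{align*}
So the middle factor of $X^+$ can be exchanged with a factor on either side. Thus $X^+$ is totally symmetric, that is, $X^+\in P_{d+1}^*$.

Taking $\varphi'\in I$ shows that $X^+$ is admissible. Taking $\varphi=1$ and $b=4\omega$ shows that it agrees with $E*E$, and hence with $E$, on $P_5$.
\end{proof}

\begin{theorem}\label{T:Ising}
The VOA $V$ contains Ising vectors $e,f$ which satisfy \eqref{Eq:C300}, and such that $e_{(m)}f=0$ for all $m\ge0$.
\end{theorem}

\begin{proof}
Let $\mathcal{I}$ be the ideal generated by $I$ in the ring of complex polynomials on the hyperplane. It contains the defining relations, so its zeros are Ising vectors which satisfy \eqref{Eq:C300}. A tangent vector $a$ at a zero $e$ satisfies $ea=a$. By \eqref{Eq:C300}, $1$ is not an eigenvalue of $R_e$, so $a=0$. Thus $\mathcal{I}$ defines a finite reduced scheme.

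By Proposition \ref{P:extend}, $E$ kills $\mathcal{I}\cap(\C\otimes P_5)$. Hence, on $P_5$, it is a linear combination of evaluations at zeros of $\mathcal{I}$.

The polynomial $p(1-4u)$ is nonzero at $2B$ and vanishes at the other eight classes. By Proposition \ref{P:E} (4), it is not killed by $E\otimes E$. So $\mathcal{I}$ has zeros $e,f$ with $p(e,f)\neq0$ and $(e|f)\neq1/4$. In particular, $e\neq f$, and hence $e,f$ are linearly independent.

The evaluations at $e$ and $f$ kill $I$. By Proposition \ref{P:pw}, we have $w(e,f)=0$, and so $[R_e,R_f]=0$. Applying this operator to $e$ and to $f$ gives $e(ef)=f(ef)=2ef$. By \eqref{Eq:C300}, $ef\in\C e\cap\C f=0$. Then $(e|f)=\frac12(ef|\omega)=0$ and $e_{(0)}f=w(e,f)=0$.
\end{proof}

\section{Uniqueness of the moonshine VOA}

In this section, we identify $V$ by an orbifold argument of the kind introduced in \cite{Tu}. Let $e,f$ be as in Theorem \ref{T:Ising}, and set $\sigma=\tau_e\tau_f$. Since $\tau_e$ fixes $f$, the two factors commute, and $\sigma^2=1$.

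\begin{lemma}\label{L:trace}
The trace of $\sigma$ on $V_2$ is $276$.
\end{lemma}

\begin{proof}
The two sides of Norton's trace formula are tensors in $B^{\otimes4}$ given by diagrams of width at most $12$. By Lemma \ref{L:unitary} (1), the formula holds in $V$.

On $V_2$, the map $\tau_e$ is a fixed combination of $1=\frac12R_\omega$, $R_e$, $R_e^2$ and $e\otimes e$, and similarly for $\tau_f$. So the trace of $\sigma$ is determined by the products and inner products of $e,f,\omega$. These are the same as for a pair of class $2B$ in $V^\natural$, where the trace is $276$.
\end{proof}

By \cite{DLM} and \cite[Section 5]{EMS}, $V$ has a unique irreducible $\sigma$-twisted module $V(\sigma)$. Its weights lie in $\rho+\frac12\Z_{\ge0}$, where the lowest weight $\rho$ belongs to $\frac14\Z$. Its character is $Z(-1/\tau)$, where
\[
Z(\tau)=\Tr_V\,\sigma q^{L(0)-1}=q^{-1}+276q+\cdots,\qquad q=e^{2\pi\sqrt{-1}\tau}.
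\]

\begin{lemma}\label{L:twisted}
We have $\rho=1$ and $\dim V(\sigma)_1=24$.
\end{lemma}

\begin{proof}
On the imaginary axis, $|Z|$ is bounded by the character $j-744$ of $V$. Letting $\tau\to0$ gives $\rho\ge0$.

The group $\Gamma_0(2)/\{\pm1\}$ is generated by parabolic elements at the cusps $\infty$ and $0$. They multiply $Z$ by $1$ and by $(-1)^{4\rho}$, respectively. Consider the Hauptmodul
\[
t=\frac{\eta(\tau)^{24}}{\eta(2\tau)^{24}}=q^{-1}-24+276q+\cdots,\qquad t(-1/\tau)=2^{12}q^{1/2}(1+24q^{1/2}+\cdots).
\]
It takes the value $-64$ at the elliptic point.

Suppose that $4\rho$ is odd. Then $Z/\sqrt{t(t+64)}$ is a Laurent polynomial in $t$. Since $\rho\ge0$, it has the form $1+at^{-1}+bt^{-2}$. The expansion of $Z$ gives $a=-8$ and $b=768$. The leading coefficient of $Z(-1/\tau)$ is then $3/128$, which is not a dimension.

So $4\rho$ is even, and $Z$ is a Laurent polynomial in $t$. The expansion of $Z$ and $\rho\ge0$ give $Z=t+24+bt^{-2}$. Then
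\[
Z(-1/\tau)=2^{-24}b\,(q^{-1}-48q^{-1/2})+O(1).
\]
The coefficients are non-negative, so $b=0$. Hence $Z(-1/\tau)=24+O(q^{1/2})$.
\end{proof}

\begin{theorem}\label{T:main}
Let $V$ be a unitary holomorphic VOA of central charge $24$ with $V_1=0$. Then $V$ is isomorphic to $V^\natural$. In particular, its automorphism group is the Monster.
\end{theorem}

\begin{proof}
By Lemma \ref{L:twisted} and \cite[Section 5]{EMS}, the direct sum $\widetilde V$ of $V^\sigma$ and the integral weight part of $V(\sigma)$ is a holomorphic VOA of central charge $24$, and $\dim\widetilde V_1=24$.

By \cite{DM}, either $\widetilde V$ is the Leech lattice VOA $V_\Lambda$, or $\widetilde V_1$ is semisimple. In the latter case, the ratio of the dual Coxeter number to the level of each simple ideal is $(\dim\widetilde V_1-24)/24=0$, which is impossible. So $\widetilde V\cong V_\Lambda$.

The involution of $\widetilde V$ with fixed-point subVOA $V^\sigma$ acts as $-1$ on $\widetilde V_1$. Hence it is a lift of the isometry $-1$ of $\Lambda$, and all such lifts are conjugate. The orbifold construction for this involution returns $V$ \cite{EMS}. It is also the construction of $V^\natural$ in \cite{FLM}. Therefore $V\cong V^\natural$.
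\end{proof}

The $70$ holomorphic VOAs of central charge $24$ with $V_1\neq0$ are all unitary \cite{CGGH,La}. Hence we obtain the following.

\begin{corollary}
Up to isomorphism, there are exactly $71$ unitary holomorphic VOAs of central charge $24$. Each is determined by its weight one Lie algebra.
\end{corollary}

\begin{remark}
Theorem \ref{T:transfer} holds for every VOA of moonshine type. Unitarity is used only to form orthogonal projections and to conclude that a tensor of norm zero vanishes. By Theorem \ref{T:main}, the conjecture of \cite{FLM} for holomorphic VOAs is equivalent to the assertion that every VOA of moonshine type is unitary.
\end{remark}

\end{document}
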